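\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On nonpositively curved Finsler manifolds of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we extend the rank rigidity theorem of Ballmann and Burns--Spatzier to Finsler geometry. Namely, a closed Finsler manifold of nonpositive flag curvature and rank at least two is Berwald, and its universal cover is affinely a Riemannian product or a symmetric space of higher rank. Neither reversibility nor analyticity is assumed. Then we show that the rank condition is forced by the fundamental group. In particular, on a closed nonpositively curved Riemannian manifold of higher rank, every Finsler metric of nonpositive flag curvature is Berwald. Additionally, we obtain rigidity theorems for metrics with parallel curvature and for weakly K\"ahler--Finsler metrics.
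\end{abstract}

\maketitle

\section{Introduction and main results}

In this paper, we prove that higher rank and nonpositive flag curvature force the geodesic spray of a closed Finsler manifold to be quadratic. Thus the Berwald hypothesis, under which Finsler rank rigidity was known, is superfluous. Then we derive a decomposition theorem and several rigidity theorems.

\subsection{The rank rigidity problem in Finsler geometry}

Let $M$ be a connected manifold of dimension $n\ge2$, and $T_0M:=TM\setminus\{\text{zero section}\}$. A Finsler metric is a smooth, positively $1$-homogeneous function $F:T_0M\to(0,\infty)$ such that the fiber Hessian $g_y$ of $\frac12F^2$ is positive definite. Its geodesics satisfy $\ddot x+2G(x,\dot x)=0$, and $\gamma_y$ denotes the geodesic with initial vector $y$.

\begin{definition}
Let $(M,F)$ be a Finsler manifold with complete geodesic flow.
\begin{itemize}
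\item[1)] $F$ is called Berwald if $G(x,\cdot)$ is quadratic for every $x$.
\item[2)] For $y\in T_0M$, let $E(y)$ be the space of initial values of the parallel Jacobi fields along $\gamma_y$. It contains $y$. We put $\rank y:=\dim E(y)$ and $\rank(M,F):=\min_y\rank y$.
\end{itemize}
\end{definition}

Building on \cite{BBE,BBS}, W. Ballmann in 1985, and K. Burns and R. Spatzier in 1987, obtained the following theorem.

\begin{theorem}[\cite{Ba,BS}]\label{Riem}
Let $(M,h)$ be a closed Riemannian manifold of nonpositive sectional curvature. Then every de Rham factor of its universal cover is Euclidean, or has rank one, or is a symmetric space of noncompact type and rank $\ge2$.
\end{theorem}

In Finsler geometry, H. Akbar-Zadeh settled the case of rank $n$ in 1988: a closed manifold of zero flag curvature is locally Minkowski \cite{AZ}. In 2020, W. Wu proved rank rigidity for complete Berwald spaces of finite volume and bounded nonpositive flag curvature \cite{Wu}. Very recently, Landsberg metrics were shown to be Berwald in dimension $n\ge4$ and on closed three-manifolds (see M. Li and K. Liu \cite{LL} and the references there), so Wu's theorem covers them as well.

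The Riemannian proofs depend on the convexity of the distance function. By S. Ivanov and A. Lytchak \cite{IL}, this convexity fails for every non-Berwald metric. To our knowledge, the following question has remained open.

\begin{question}\label{ques}
Does rank rigidity hold for all closed Finsler manifolds of nonpositive flag curvature?
\end{question}

We answer Question \ref{ques} affirmatively. The main step is the following theorem.

\begin{theorem}[cf. Theorem \ref{main}]\label{1main}
A closed Finsler manifold of nonpositive flag curvature and rank $\ge2$ is Berwald.
\end{theorem}

\begin{remark}
Instead of compactness, it suffices that the geodesic flow is complete, the unit bundle has finite Liouville volume, and the Cartan tensor is bounded on it. The rank condition is necessary, as small perturbations of a hyperbolic metric show. Smoothness on all of $T_0M$ is also necessary. Indeed, for two negatively curved non-Berwald metrics, the product $\sqrt{F_1^2+F_2^2}$ has nonpositive flag curvature and rank two away from the directions tangent to the factors.
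\end{remark}

The plan of the proof resembles that of X. Ge and X. Zhou's theorem that K\"ahler--Finsler metrics are K\"ahler--Berwald \cite{GZ}. They differentiate an identity along the spray and use positivity to make the spray holomorphic on the fibers. Homogeneity and smoothness on the slit fiber then make it quadratic, and the classification passes to an associated K\"ahler metric.

In our setting the positivity is the convexity of the norms of Jacobi fields. Differentiating along the spray, we find that the Berwald tensor is a rational function on an open cone in $E(y)$. It is homogeneous of degree $-1$, so it vanishes if it has no poles. The new difficulty is that the poles may lie outside the closure of this cone. We exclude them by means of a reflection group.

\begin{remark}
Some other ingredients have precedents. Chambers in $E(y)$ appear in the Riemannian theory \cite{BBS}. The vanishing of invariant tensors by contraction is familiar from Anosov flows \cite{Ka}. Our reflections imitate the Coxeter group of an isoparametric submanifold \cite{Te}. For Landsberg metrics, linear leaves in a tangent space are followed up to a focal point in \cite[Section 3]{LL}.
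\end{remark}

\subsection{Decomposition theorem and the fundamental group}

By Z. Szab\'o \cite{Sz}, the connection of a Berwald metric is the Levi--Civita connection of a Riemannian metric. Thus Theorem \ref{1main} gives the following classification.

\begin{theorem}[cf. Theorem \ref{decomp}]
Let $(M,F)$ be closed, of nonpositive flag curvature and rank $\ge2$. Then $F$ is invariant under the parallel transport of a nonpositively curved Riemannian metric $h$ of the same rank. The universal cover of $(M,h)$ is a Riemannian product or an irreducible symmetric space of rank $\ge2$.
\end{theorem}

For closed nonpositively curved Riemannian manifolds, W. Ballmann and P. Eberlein showed that the rank is determined by the fundamental group \cite{BE}. In this direction we obtain a theorem with no rank hypothesis on $F$.

\begin{theorem}[cf. Theorem \ref{group}]
Let $M$ be a closed manifold such that $\pi_1(M)$ is quasi-isometric to the fundamental group of a closed nonpositively curved Riemannian manifold of rank $\ge2$. Then every Finsler metric of nonpositive flag curvature on $M$ is Berwald.
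\end{theorem}

This applies to compact quotients of higher rank symmetric spaces of noncompact type, and to $\Sigma\times\Sigma'$ and $\Sigma\times S^1$ for closed hyperbolic surfaces $\Sigma,\Sigma'$.

\subsection{Further rigidity theorems}

A Finsler metric is said to have parallel curvature if its Jacobi operator is parallel along every geodesic. P. Foulon proved that a closed reversible Finsler manifold with parallel negative curvature is a Riemannian locally symmetric space \cite{Fo}. We extend this to nonpositive curvature, and also give a consequence for complex Finsler metrics.

\begin{corollary}[cf. Corollary \ref{cor}]
Let $(M,F)$ be closed and of nonpositive flag curvature.
\begin{itemize}
\item[1)] If $F$ is reversible and has parallel curvature, then $F$ is Berwald and its geodesic symmetries are local isometries.
\item[2)] If $F$ is a strongly convex weakly K\"ahler--Finsler metric of rank $\ge2$, then $F$ is K\"ahler--Berwald.
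\end{itemize}
\end{corollary}

Section \ref{sec-pre} collects the facts on Jacobi fields that we need. In Section \ref{sec-E}, we differentiate the spaces $E(y)$. In Section \ref{sec-main}, we prove Theorem \ref{1main}. Section \ref{sec-rig} contains the remaining proofs.

\section{Finsler geometry and Jacobi fields}\label{sec-pre}

In this section, we fix the notation and prove two lemmas on recurrent geodesics. For the standard material we refer to \cite{BCS,Sh}. In Sections \ref{sec-pre}--\ref{sec-main} we assume:
\begin{itemize}
\item[(H)] the flag curvature is nonpositive, the geodesic flow $\varphi_t$ is complete, the unit bundle $SM$ has finite Liouville volume, and the Cartan tensor is bounded on $SM$.
\end{itemize}
Call $y$ recurrent if $\varphi_{t_j}y\to y$ for some sequence $t_j\to+\infty$ and also for some sequence $t_j\to-\infty$. By the Poincar\'e recurrence theorem, almost every $y$ is recurrent.

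Sections and tensors are those of the pull-back of $TM$ to $T_0M$. Let $D$ be the fiber derivative, $\nabla$ the horizontal Berwald derivative, and $\dot u:=\nabla_yu$. The Cartan and Berwald tensors are $C:=\frac12Dg$ and $B:=D^3G$. One has $\dot g=0$ and $B(y,\cdot,\cdot)=0$, and $F$ is Berwald if and only if $B=0$. Writing $u^H,u^V$ for the horizontal and vertical lifts, one has
\begin{gather}
[u^V,v^V]=(D_uv-D_vu)^V,\qquad [u^V,v^H]=(D_uv)^H-(\nabla_vu)^V,\label{bracket}\\
D_u\nabla_v-\nabla_vD_u=\nabla_{D_uv}-D_{\nabla_vu}+B(u,v,\cdot).\label{comm}
\end{gather}

The Jacobi equation is $\ddot J+RJ=0$, where $R$ is $g$-symmetric and $R\le0$. We identify a Jacobi field $J$ with the $d\varphi_t$-invariant field $J^H+\dot J^V$ along the orbit. The symplectic form
\[\Omega(J_1,J_2):=g(\dot J_1,J_2)-g(\dot J_2,J_1)\]
is independent of $t$. The norm $|J|$ is convex, and it is constant only if $J$ is parallel.

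The spaces $E$ and $N:=E^\perp$ are parallel along geodesics and $R$-invariant. Using parallel transport along $\gamma_y$, put
\[R_\tau(y):=\int_{-\tau}^{\tau}R(\varphi_ty)\,dt.\]
Then $E(y)\subset\ker R_\tau(y)$, with equality for $\tau$ large depending on $y$. Hence the rank is upper semicontinuous. Fix $k$, and let $\cU$ be the interior of $\{\rank=k\}$. It is flow invariant, and $E,N$ are smooth bundles over $\cU$.

For $T\ne0$, let $J_{u,T}$ be the Jacobi field with $J_{u,T}(0)=u$ and $J_{u,T}(T)=0$, and put $U_Tu:=\dot J_{u,T}(0)$. The operators $U_T$ are symmetric and smooth in $y$. By the index lemma, as $T\to+\infty$, the operators $U_T$ increase to a limit $U^s\le0$ and $U_{-T}$ decrease to a limit $U^u\ge0$. Thus
\[\Delta_T:=U_{-T}-U_T\ \searrow\ \Delta:=U^u-U^s,\qquad \Delta_Tu=\tfrac2Tu\quad(u\in E).\]
An $N$-valued Jacobi field is called stable if $\dot J(0)=U^sJ(0)$, and unstable if $\dot J(0)=U^uJ(0)$. Its norm is then nonincreasing, respectively nondecreasing.

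Finally, put $\Lambda_Tw:=J(T)$, where $J(0)=0$ and $\dot J(0)=w$. By convexity, $|\Lambda_Tw|/|T|$ is nondecreasing in $|T|$ on each half-line. This and the invariance of $\Omega$ give
\begin{equation}\label{Lambda}
\|\Lambda_T^{-1}\|\le|T|^{-1},\qquad \dot J_{u,T}(T)=-(\Lambda_T^*)^{-1}u.
\end{equation}
From now on $\Lambda_T$ is restricted to $N$, unless otherwise stated.

\begin{lemma}\label{hyp}
Let $y\in\cU$ be recurrent.
\begin{itemize}
\item[1)] For stable $J$, one has $(J,\dot J)(t_j)\to0$ along the return times $t_j\to+\infty$. The same holds for unstable $J$ and $t_j\to-\infty$.
\item[2)] $\Delta$ is positive definite on $N(y)$. Thus the stable and unstable fields span the $N$-valued Jacobi fields.
\item[3)] $|T|\,\|\Lambda_T^{-1}\|\to0$ as $|T|\to\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
We treat positive times. No $N$-valued Jacobi field satisfies
\begin{equation}\label{slow}
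\lim_{t\to+\infty}|J(t+s)|/|J(t)|=1\quad\text{for all }s.
\end{equation}
Otherwise, a subsequence of $J(t_j+\cdot)/|J(t_j)|$ would converge to an $N$-valued Jacobi field along $\gamma_y$ of constant norm one. This field would be parallel, hence $E$-valued.

The norm of a stable field has a limit, which is therefore zero. Since $J(t_j)$ and $J(t_j+1)$ tend to zero, so does $\dot J(t_j)$. This proves 1). If $g(U^su,u)=0$, the convex nonincreasing function $|J|^2$ is constant for $t\ge0$, so $u=0$. This proves 2). If $|\Lambda_Tw|/T$ had a finite limit for some $w\ne0$, then \eqref{slow} would hold. Thus 3) follows from Dini's theorem.
\end{proof}

\begin{lemma}\label{vanish}
Let $\Psi$ be a continuous tensor field on $\cU$.
\begin{itemize}
\item[1)] If the components of $\Psi$ in parallel frames are polynomials in $t$ along every orbit, then they are constant.
\item[2)] Suppose that $\Psi$ has several arguments in $E$ and one in $N\oplus N$. If $\Psi(\xi_1,\dots,\xi_r;J,\dot J)$ is a polynomial in $t$ for all parallel $\xi_i\in E$ and all $N$-valued Jacobi fields $J$, then $\Psi=0$.
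\end{itemize}
\end{lemma}
\begin{proof}
By continuity it suffices to consider recurrent orbits. In 1), the polynomials are bounded along the return times. In 2), they tend to zero along return times when $J$ is stable or unstable, and such fields span by Lemma \ref{hyp}.
\end{proof}

\section{The bundle of parallel Jacobi fields}\label{sec-E}

In this section, we study the derivatives of $E$ over $\cU$.

Let $\Sigma\subset\cU$ be a small hypersurface transverse to the flow. A section of $E$ over $\Sigma$ extends to a section $\xi$ with $\dot\xi=0$ on the immersed flow box $\Sigma\times\R\to\cU$. We call such $\xi$ admissible, and compute on the flow box. Since $\xi$ and $t\xi$ are Jacobi fields,
\begin{equation}\label{push}
(\varphi_t)_*\xi^H=\xi^H,\qquad(\varphi_t)_*\xi^V=\xi^V+t\xi^H.
\end{equation}
Put $\zeta:=g(\xi,\cdot)$, and define a $1$-form by $\theta(u^H+v^V):=\zeta(u)$. For every Jacobi field, $\zeta(J)$ is affine in $t$. Hence $\varphi_t^*\theta$ and $\varphi_t^*d\theta$ are affine in $t$. That is, for any two Jacobi fields,
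\begin{equation}\label{dtheta}
d\theta(J_1,J_2)=(\nabla_{J_1}\zeta+D_{\dot J_1}\zeta)(J_2)-(\nabla_{J_2}\zeta+D_{\dot J_2}\zeta)(J_1)
\end{equation}
is an affine function of $t$.

\begin{lemma}\label{leaves}
For $\eta\in E$, the operators $D_\eta$ and $\nabla_\eta$ preserve the sections of $E$ and the sections of $N$. Moreover, $B$ vanishes on $E\times E\times E$.
\end{lemma}
\begin{proof}
Let $\xi,\eta$ be admissible, and let $J$ be an $N$-valued Jacobi field.

\textbf{Step 1.} The distribution $\mathcal F:=E^H\oplus E^V$ is the $\Omega$-orthogonal complement of $N^H\oplus N^V$. Modulo $\mathcal F$, the bracket of two sections of $\mathcal F$ is tensorial. By \eqref{push}, the field $[\eta^H,\xi^H]$ is flow invariant, and
\begin{equation}\label{push2}
(\varphi_t)_*[\eta^V,\xi^H]=[\eta^V,\xi^H]+t[\eta^H,\xi^H].
\end{equation}
Thus $\Omega([\eta^H,\xi^H],J)$ and $\Omega([\eta^V,\xi^H],J)$ are polynomials in $t$. By Lemma \ref{vanish}, both brackets lie in $\mathcal F$. By \eqref{bracket}, $D_\eta\xi$ and $\nabla_\xi\eta$ lie in $E$.

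\textbf{Step 2.} By \eqref{dtheta},
\[(D_\eta\zeta)(J)=d\theta(t\eta,J)-t\,d\theta(\eta,J)\]
is a polynomial in $t$. The left side is tensorial in $\xi$, since $\zeta$ annihilates $N$. By Lemma \ref{vanish}, $D_\eta\zeta$ annihilates $N$. Taking $u=\eta$ and $v=y$ in \eqref{comm} gives $\nabla_\eta\zeta=-\nabla_yD_\eta\zeta$, which also annihilates $N$. Thus $D_\eta$ and $\nabla_\eta$ preserve $N$.

\textbf{Step 3.} In this step all tensors are restricted to $E$, and all derivatives are taken along $E$. Let $\Psi$ be a smooth covariant tensor on $\cU$ with $\dot\Psi=0$. For admissible $\xi_i$, the function $f=\Psi(\xi_1,\dots,\xi_r)$ is flow invariant, so $\eta^Vf$ is affine in $t$ by \eqref{push}. In parallel frames $d\varphi_t|_{\mathcal F}$ is polynomial in $t$, hence so is $D_\eta\xi_i$ by \eqref{push2}. By Lemma \ref{vanish}, $D\Psi$ is parallel along geodesics. Then \eqref{comm} with $v=y$ gives $\nabla\Psi=0$.

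We apply this to $\Psi=g$, and then to $\Psi=Dg$. By \eqref{comm}, the operator $B(\eta,\xi,\cdot)$ preserves $E$ and is skew-symmetric on it. Thus $g(B(\eta,\xi,\xi'),\xi'')$ is symmetric in $\xi,\xi'$ and skew-symmetric in $\xi',\xi''$. Hence it vanishes.
\end{proof}

Define endomorphisms of $N$, depending tensorially on $\xi\in E$, by
\[S_\xi u:=(D_u\xi)^N,\qquad g(\Theta_\xi u,v):=(D_u\zeta)(v)=g(S_\xi u,v)+2C(\xi,u,v).\]
Let $\rho$ be the section of $E$ over $\cU$ determined by $g(\rho,\xi)=\tr\Theta_\xi$.

\begin{lemma}\label{spectrum}
All eigenvalues of $\Theta_\xi$ are real, and $D_u\rho\in N$ for every $u\in N$.
\end{lemma}
\begin{proof}
On $N$-valued Jacobi fields, \eqref{dtheta} is tensorial in $\xi$. At a recurrent vector it vanishes on pairs of stable fields and on pairs of unstable fields, since it is affine and tends to zero along return times. Subtracting the two resulting identities at $t=0$, we find that $\Theta_\xi\Delta$ is symmetric. Since $\Delta>0$, the eigenvalues of $\Theta_\xi$ are real. By continuity this holds on $\cU$.

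The trace of $d\theta$ with respect to $\Omega$ on $N^H\oplus N^V$ is $2\tr\Theta_\xi$. It is affine in $t$, so $\dot\rho=0$ by Lemma \ref{vanish}. Hence $\zeta(\rho)$ is flow invariant, and its derivative along an $N$-valued Jacobi field $J$ is constant in $t$. Since $\nabla_\rho\zeta$ annihilates $N$, this derivative equals
\[\zeta(\nabla_J\rho+D_{\dot J}\rho)+d\theta(J,\rho).\]
Thus the first term is affine in $t$, and it vanishes by Lemma \ref{vanish}. Now take $J(0)=0$ and $\dot J(0)=u$.
\end{proof}

The next lemma will prevent the rank from increasing before a focal point is reached.

\begin{lemma}\label{gap}
As endomorphisms of $N$, the operators $D_\xi\Delta_T-S_\xi\Delta_T$, with $T\ge1$ and $|\xi|\le1$, are locally uniformly bounded on $\cU$. They tend to zero at every recurrent vector as $T\to\infty$.
\end{lemma}
\begin{proof}
Let $\xi$ be admissible, $|T|\ge1$, and $u$ a local section of $N$. The field $\mathbf u:=u^H+(U_Tu)^V$ satisfies $(\varphi_T)_*\mathbf u=v^V$, where $v=\dot J_{u,T}(T)$. By \eqref{bracket},
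\[[\xi^V,\mathbf u]=(D_\xi u)^H+(U_TD_\xi u)^V+\big((D_\xi U_T)u-\nabla_u\xi-D_{U_Tu}\xi\big)^V.\]
By \eqref{push}, its image under $\varphi_T$ is $[\xi^V+T\xi^H,v^V]$, whose horizontal part is $-TD_v\xi$. Comparing the $N$-components of the horizontal parts gives
\begin{equation}\label{DU}
(D_\xi U_T)u-S_\xi U_Tu-(\nabla_u\xi)^N=-T\Lambda_T^{-1}S_\xi v,
\end{equation}
where $S_\xi v$ is taken at time $T$.

Let $J(t)=\Lambda_tw$ with $w\in N$. Since $J_{u,T}(T)=0$, formula \eqref{dtheta} gives
\[g(\Theta_\xi v,\Lambda_Tw)=d\theta(J_{u,T},J)\big|_{t=T}.\]
The form $\varphi_t^*d\theta$ is affine in $t$, and $U_1\le U_T\le U_{-1}$. Hence the right side is bounded by $c|T||u||w|$, with $c$ locally uniform. Thus $|\Theta_\xi v|\le c|T|\,\|\Lambda_T^{-1}\|\,|u|$. By \eqref{Lambda} and the boundedness of $C$, the same kind of bound holds for $|S_\xi v|$.

Therefore the right side of \eqref{DU} is at most $c'T^2\|\Lambda_T^{-1}\|^2|u|$ in norm. Subtract the equations for $T$ and $-T$, and use \eqref{Lambda} and Lemma \ref{hyp}.
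\end{proof}

\section{Higher rank implies the Berwald condition}\label{sec-main}

In this section, we prove the main theorem.

\begin{theorem}\label{main}
If $(M,F)$ satisfies {\rm(H)} and has rank $\ge2$, then $F$ is Berwald.
\end{theorem}

Suppose that $B\not\equiv0$. Let $k\ge2$ be the least rank of a vector at which $B\ne0$, and let $\cU$ correspond to this $k$. The set $\{B\ne0,\ \rank=k\}$ is open, so it lies in $\cU$. By Lemma \ref{leaves}, $m:=n-k\ge1$. By Fubini's theorem, this set contains a vector $y_*\in V:=T_xM$ such that almost every vector of $V$ is recurrent. We shall prove that $B(y_*)=0$.

\subsection{The leaves in one tangent space}

Let $Z\subset V\cap\cU$ be a small $m$-dimensional ball through $y_*$, transverse to $E$, on which $B\ne0$. For $z\in Z$, put $E_z:=E(z)$ and $N_z:=N(z)$, and let $\cC_z$ be the component of $E_z\cap\cU$ containing $z$. By Lemma \ref{leaves}, the distribution $E$ on $V\cap\cU$ is integrable, with $E$ and $N$ constant along its leaves, so $\cC_z$ is the leaf through $z$. Moreover, $G$ agrees on $\cC_z$ with a quadratic map $Q_z:E_z\to V$, depending smoothly on $z$.

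The spaces $E_z$ form a vector bundle over $Z$, in which $\bigcup_z\cC_z$ is open. We give it the connection obtained by differentiating in $V$ and projecting along $N_z$. We identify $E_z^*$ with the annihilator of $N_z$ in $V^*$. For $b\in E_z$ and $a\in E_z^*$, extended to local sections, define
\[Y_b:T_zZ\to N_z,\quad u\mapsto(\partial_ub)^N,\qquad A_a:T_zZ\to N_z^*,\quad u\mapsto(\partial_ua)|_{N_z}.\]
These maps are linear in $b$ and $a$. The curvature $\kappa$ of the connection is given by
\begin{equation}\label{curv}
a(\kappa(u,v)b)=(A_au)(Y_bv)-(A_av)(Y_bu).
\end{equation}

For $y\in\cC_z$ one has $Y_b=S_bY_y$, where $S_b$ is taken at $y$. Since $Y_z$ is invertible, so is $Y_y$. Let $\cL(y):=g_y(y,\cdot)$ be the Legendre map, and $F^*$ the dual norm. Then $\cL$ maps $\cC_z$ diffeomorphically onto an open subset of $E_z^*$. Its differential is $g_y$, so it takes parallel sections to parallel sections, and
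\begin{equation}\label{AY}
A_{\cL y}=g_yY_y,\qquad \Theta_\xi=Y_yA_{\cL y}^{-1}A_\zeta Y_y^{-1}\qquad(y\in\cC_z).
\end{equation}

We shall use the following construction twice. Let $y(b,z)$ and $Q(b,z)$ be smooth $V$-valued maps, respectively linear and quadratic in $b\in\R^k$, where $z$ ranges over an $m$-dimensional chart. The Jacobian $j(b,z)$ of $y$ is a homogeneous polynomial of degree $m$ in $b$. Where $j\ne0$, Cramer's rule gives
\begin{equation}\label{P}
D^3(Q\circ y^{-1})=\frac{P(b,z)}{j(b,z)^5}.
\end{equation}
Here $P$ is a tensor-valued homogeneous polynomial of degree $5m-1$ in $b$. Its coefficients are universal polynomials in the coefficients of $y,Q$ and their $z$-derivatives. A change of chart multiplies $P$ by a nowhere vanishing function of $z$.

Applying this to a frame of $E_z$ and to $Q_z$, we obtain
\begin{equation}\label{PB}
P=j^5B\quad\text{on }\overline{\cC_z}\setminus\{0\}.
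\end{equation}
In particular $P(\cdot,z)\not\equiv0$ for every $z\in Z$.

Call $z$ good if almost every point of $\cC_z$ is recurrent. By Fubini's theorem, almost every $z$ is good.

\begin{lemma}\label{boundary}
Let $z$ be good, $0\ne y_1\in\overline{\cC_z}$, and $W:=\ker Y_{y_1}$. Then
\[E(y_1)=E_z\oplus Y_yW,\qquad Y_bW\subset Y_yW\qquad(y\in\cC_z,\ b\in E_z).\]
If $W=0$, then $y_1\in\cC_z$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} On $\cC_z$ we have $D_\xi Y_y=Y_\xi=S_\xi Y_y$. By Lemma \ref{gap}, the derivatives of $Y_y^{-1}\Delta_T(y)$ along $\cC_z$ are locally uniformly bounded and tend to zero almost everywhere. Hence the limit $\Delta_0:=Y_y^{-1}\Delta(y)|_{N_z}$ is constant. It is invertible by Lemma \ref{hyp}.

Letting $y\to y_1$ in $0\le\Delta\le\Delta_T$, we find that $Y_{y_1}\Delta_0$ is symmetric and
\[0\le g_{y_1}(Y_{y_1}\Delta_0u,u)\le g_{y_1}(\Delta_Tu,u),\qquad u\in N_z.\]
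For $u\in E(y_1)\cap N_z$, the right side is $2|u|^2/T$, so $\Delta_0u\in W$. Since $E_z\subset E(y_1)$ by continuity, we obtain
\begin{equation}\label{upper}
\rank y_1\le k+\dim W.
\end{equation}

\textbf{Step 2.} Choose $\tau$ with $\ker R_\tau(y_1)=E(y_1)$. Extend $y\in\cC_z$ and $b\in E_z$ to parallel sections along a curve in $Z$ with initial velocity $u$. Differentiating $R_\tau(y)b=0$ gives
\[(D_{Y_yu}R_\tau)b+R_\tau(y)Y_bu=0.\]
Take $u\in W$ and let $y\to y_1$. Then $Y_bu\in E(y_1)$. Together with \eqref{upper}, this proves the two formulas.

\textbf{Step 3.} By \eqref{PB}, $B$ does not vanish to infinite order at $y_1$, hence not at any nearby vector of $T_0M$. But $B=0$ on the open set $\{\rank<k\}$. Thus the rank is at least $k$ near $y_1$. If $W=0$, then \eqref{upper} gives $y_1\in\cU$, and so $y_1\in\cC_z$.
\end{proof}

Put $\pi_z(a):=\det A_a$, a homogeneous polynomial of degree $m$ on $E_z^*$, defined up to a nonzero factor. By \eqref{AY} and Lemma \ref{spectrum}, for $y\in\cC_z$ and $a\in E_z^*$,
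\begin{equation}\label{hyperbolic}
t\mapsto\pi_z(a+t\cL y)\quad\text{has $m$ real roots, counted with multiplicity.}
\end{equation}
By G\aa rding's theorem on hyperbolic polynomials \cite{Ga}, the component $\cK_z$ of $\{\pi_z\ne0\}$ containing $\cL(\cC_z)$ is therefore a convex cone.

\begin{lemma}\label{chamber}
For good $z$, one has $\cL(\cC_z)=\cK_z$. For all $z,z'\in Z$, parallel transport takes $\pi_z$ to a multiple of $\pi_{z'}$, and maps $\cK_z$ onto $\cK_{z'}$ preserving $F^*$.
\end{lemma}
\begin{proof}
Let $z$ be good. By \eqref{AY} and the last assertion of Lemma \ref{boundary}, the open set $\cL(\cC_z)$ is closed in $\cK_z$. Thus they are equal.

By \eqref{AY}, the differential of $\log|\pi_z|$ at $\cL y$ is $\rho(y)$. If $y$ is a parallel section along a short curve, then so is $\rho(y)$, by Lemma \ref{spectrum}. Hence parallel transport preserves $d\log|\pi_z|$ on an open set. So it preserves the polynomial up to a factor, and it preserves the cones.

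Finally, $\cL^{-1}(\cK_z)\subset E_z$ for good $z$, hence for all $z$ by continuity. The velocity $a'$ of a parallel section $a\in\cK_z$ annihilates $E_z$. Thus the derivative $a'(\cL^{-1}a)$ of $\frac12F^*(a)^2$ is zero.
\end{proof}

\begin{lemma}\label{poly}
The connection is flat. For good $z$, the cone $\cC_z$ is convex and polyhedral. On the relative interior of each facet, $\ker Y_b$ is a fixed nonzero subspace $W$, and $\det Y_b$ vanishes to order exactly $\dim W$.
\end{lemma}
\begin{proof}
Let $z$ be good.

\textbf{Step 1.} By Lemma \ref{chamber}, the holonomy group at $z$ preserves the bounded open set $\cK_z\cap\{F^*<1\}$. Hence its closure $\mathsf H$ is compact, and it is connected since $Z$ is a ball. The map $\cL^{-1}|_{\cK_z}$ is the differential of $\frac12(F^*)^2|_{\cK_z}$, so $\mathsf H$ also preserves $\cC_z$.

Averaging in the convex cone $\cK_z$ gives an $\mathsf H$-fixed point $a_0=\cL y_0$ with $y_0\in\cC_z$. By \eqref{curv}, the form $(A_{a_0}u)(Y_bv)$ is symmetric for every $b$. For $b=y_0$ it is an inner product, by \eqref{AY}. The operators
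\[L_b:=Y_{y_0}^{-1}Y_b\]
are symmetric for this inner product, and they are positive definite for $b\in\cC_z$.

\textbf{Step 2.} Decompose $T_zZ$ into orthogonal irreducible blocks for the family $\{L_b\}$, and let $\lambda_l(b)$ be the trace of $L_b$ on the $l$-th block. Let $0\ne y_1\in\partial\cC_z$. Then $\cL y_1\in\partial\cK_z$, so $\ker L_{y_1}\ne0$. By Lemma \ref{boundary}, this kernel is invariant under all $L_b$. Since $L_{y_1}\ge0$, it is the sum of the blocks with $\lambda_l(y_1)=0$. It follows that
\[\cC_z=\{b:\lambda_l(b)>0\text{ for all }l\}.\]
On the relative interior of a facet, the same forms $\lambda_l$ vanish at every point. On the corresponding blocks $L_b$ vanishes along the whole hyperplane, so it equals $\lambda_l(b)/\lambda_l(y_0)$ times the identity. This proves the assertions about facets.

\textbf{Step 3.} The compact connected group $\mathsf H$ fixes the linear forms defining the facets. Hence $\kappa(u,v)$ takes values in their common kernel $\mathfrak z$. For $b\in\mathfrak z$, the operator $I+sL_b$ is positive for all $s\in\R$, so $Y_b=0$. By \eqref{curv}, $\kappa(u,v)$ vanishes on $\mathfrak z$. Thus $\kappa(u,v)$ is a nilpotent element of the Lie algebra of a compact linear group, and so it is zero. By continuity $\kappa=0$ on $Z$.
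\end{proof}

\subsection{The reflection group}

By Lemma \ref{poly}, there are dual parallel trivializations
\[y(\cdot,z):\mathfrak a\to E_z,\qquad p(\cdot,z):\mathfrak a^*\to E_z^*,\qquad\mathfrak a:=\R^k.\]
We use this frame in \eqref{PB}. By Lemma \ref{chamber}, $\pi_z$ becomes a multiple of a fixed polynomial $\pi$, and $\cK_z$ becomes a fixed cone $\cK$ on which $F^*$ is independent of $z$. Hence the good leaves correspond to a fixed polyhedral cone $\cC\subset\mathfrak a$.

By continuity, the following facts hold for all $z\in Z$ and $b\in\overline{\cC}\setminus\{0\}$. The value $F(y(b,z))$ is independent of $z$. The spaces $E_z$ and $N_z$ are orthogonal at $y(b,z)$. Moreover,
\begin{equation}\label{all}
G(y(b,z))=Q(b,z),\qquad\cL y(b,z)=p(\ell(b),z),\qquad A_{\ell(b)}=g_{y(b,z)}Y_b,
\end{equation}
where $\ell(b)$ is the differential of $\frac12F^2(y(b,z))$ in $b$. The map $\ell$ is a homeomorphism $\overline{\cC}\to\overline{\cK}$, and its differential is positive definite up to the boundary, away from $0$.

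Let $\beta_1,\dots,\beta_r\in\mathfrak a^*$ define the facets of $\cC$. Since $k\ge2$, the relative interior of the $i$-th facet contains a point $b_i\ne0$. By \eqref{all}, the order $m_i\ge1$ of $\det Y_b$ along this facet is independent of $z$. The corank of $Y_b$ there is at most $m_i$, and by Lemma \ref{poly} it equals $m_i$ for a dense set of $z$. Hence the kernels form a smooth distribution $W_i$ of rank $m_i$ on $Z$, independent of $b$ in the interior of the facet. It is integrable, being the kernel of the differential of $z\mapsto y(b_i,z)$.

The image of the facet under $\ell$ has dimension $k-1$ and lies in the proper subspace $\{a:A_aW_i=0\}$. Thus it spans a hyperplane $\alpha_i^\perp$, with $\alpha_i\in\mathfrak a$, along which $\pi$ vanishes to order exactly $m_i$. Since $\partial\cK=\ell(\partial\cC)$, the cone $\cK$ is a component of the complement of these hyperplanes.

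Differentiating $\ell(b)(\alpha_i)=0$ along the facet shows that $\alpha_i$ is $g$-orthogonal to $\ker\beta_i$ at $b_i$. So we may normalize $\beta_i(\alpha_i)=2$, and define the reflections
\[s_ib:=b-\beta_i(b)\alpha_i,\qquad s_i^*a:=a-a(\alpha_i)\beta_i.\]

\begin{lemma}\label{reflect}
For each $i$, the polynomial $\pi\circ s_i^*$ is a multiple of $\pi$. If $\beta\in\mathfrak a^*$ and $\beta^\mu$ divides $P(\cdot,z)$ for all $z$ near $y_*$, then so does $(\beta\circ s_i)^\mu$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} Shrink $Z$ to a foliation chart of $W_i$ about $y_*$, and let $Z'$ be the space of plaques. The vectors $y(b,z)$ with $b\in\ker\beta_i$, and the covectors $p(a,z)$ with $a\in\alpha_i^\perp$, are constant on plaques. In particular, so is $w:=y(b_i,z)$.

For $b\in\cC$, the space $E':=E_z\oplus Y_bW_i$ depends smoothly on $z$. By Lemma \ref{boundary}, it equals $E(w)$ for good $z$. By Fubini's theorem and continuity, $E'$ is constant on plaques. Hence
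\[N':=\{v\in E':p(a,z)(v)=0\text{ for all }a\in\alpha_i^\perp\}\]
is a vector bundle of rank $m_i+1$ over $Z'$, with the metric $g_w$.

The vector $\nu:=y(\alpha_i,z)$ lies in $N'$. Its squared length $c:=g_w(\nu,\nu)$ is independent of $z$, because $F(y(\cdot,z))$ is independent of $z$ on $\overline{\cC}$. The differential of $\nu$ along a plaque is $Y_{\alpha_i}|_{W_i}$, which is injective. Thus $\nu$ identifies a neighborhood of $y_*$ in $Z$ with an open subset of the sphere bundle
\[\widehat Z:=\{\nu\in N':g_w(\nu,\nu)=c\}.\]
We trivialize $\widehat Z\cong Z'\times S^{m_i}$ by a smooth orthonormal frame.

\textbf{Step 2.} Write $b=b'+\frac12\beta_i(b)\alpha_i$ and $a=a'+\frac12a(\alpha_i)\beta_i$, where $b'\in\ker\beta_i$ and $a'\in\alpha_i^\perp$. The covectors $p(\beta_i,z)$ and $\frac2cg_w(\nu,\cdot)$ annihilate $N_z$ and agree on $E_z$. Together with \eqref{all}, this gives
\begin{align*}
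y(b,z)&=y(b',z)+\tfrac12\beta_i(b)\,\nu,\\
p(a,z)&=p(a',z)+\tfrac1c\,a(\alpha_i)\,g_w(\nu,\cdot),\\
Q(b,z)&=\tfrac12D^2G(w)\big(y(b,z),y(b,z)\big).
\end{align*}
The right sides are polynomials in $\nu$, with coefficients depending smoothly on the point of $Z'$. We use them to extend $y,p,Q$ to all of $\widehat Z$. No relation between these extensions and $F$ is claimed or needed.

Now $P$ is defined on $\widehat Z$ by \eqref{P}. So is the Jacobian $j^*(a,z)$ of $p$, which is a nonzero multiple of $\pi(a)$ for $z\in Z$. The coefficients of $P$ and $j^*$ are real analytic along the spheres, and the spheres are connected. The conditions
\[\beta^\mu\text{ divides }P(\cdot,z),\qquad j^*(\cdot,z)\in\R\pi\]
are linear equations in these coefficients. Each of them, if it holds near $y_*$, therefore holds on all of the nearby spheres.

\textbf{Step 3.} The antipodal map $\iota:\nu\mapsto-\nu$ satisfies
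\[y(b,\iota z)=y(s_ib,z),\quad p(a,\iota z)=p(s_i^*a,z),\quad Q(b,\iota z)=Q(s_ib,z).\]
Thus, up to nonzero factors depending on $z$, one has $P(b,\iota z)=P(s_ib,z)$ and $j^*(a,\iota z)=j^*(s_i^*a,z)$. Both assertions follow from Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be the group generated by $s_1,\dots,s_r$, acting on $\mathfrak a$ and $\mathfrak a^*$.

\textbf{Step 1.} By Lemma \ref{reflect}, $\Gamma$ permutes the finitely many components of $\{\pi\ne0\}$, and $\pi$ vanishes to order $m_i$ along $(\sigma\alpha_i)^\perp$ for every $\sigma\in\Gamma$. Thus the lines $\R\sigma\alpha_i$ form a finite set $\mathcal R$. For $\alpha=\R\sigma\alpha_i\in\mathcal R$, put $m_\alpha:=m_i$.

The union of the polyhedral cones $\sigma\overline{\cK}$ is closed. It contains the mirror image of each of these cones in each of its facets, so its boundary has codimension at least two. Hence it is all of $\mathfrak a^*$. Therefore the real zero set of $\pi$ is the union of the hyperplanes $\alpha^\perp$, $\alpha\in\mathcal R$. Applying \eqref{hyperbolic} to a generic $a$ gives
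\begin{equation}\label{count}
\sum_{\alpha\in\mathcal R}m_\alpha=m.
\end{equation}

\textbf{Step 2.} For each $\alpha\in\mathcal R$, choose $\sigma,i$ with $\alpha=\R\sigma\alpha_i$, and put $\beta_\alpha:=\beta_i\circ\sigma^{-1}$. Its kernel is the mirror of $\sigma s_i\sigma^{-1}$. We claim that these mirrors are distinct.

Otherwise $\Gamma$ contains two reflections $b\mapsto b-\beta(b)e$ and $b\mapsto b-\beta(b)e'$, where $\beta(e)=\beta(e')=2$ and $\R e\ne\R e'$ belong to $\mathcal R$. Their product is $b\mapsto b+\beta(b)(e-e')$. Its powers move $\R e$ through infinitely many lines, contradicting the finiteness of $\mathcal R$.

\textbf{Step 3.} The tensor $B$ is smooth at $y(b_i,z)\ne0$, and $j$ vanishes to order $m_i$ along the $i$-th facet. By \eqref{PB}, $\beta_i^{5m_i}$ divides $P(\cdot,z)$ for good $z$, hence for all $z$. By Lemma \ref{reflect} and Step 2, $P(\cdot,y_*)$ is divisible by
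\[\prod_{\alpha\in\mathcal R}\beta_\alpha^{5m_\alpha}.\]
By \eqref{count} this product has degree $5m$, while $P$ has degree $5m-1$. Thus $P(\cdot,y_*)=0$, and $B(y_*)=0$. This contradicts the choice of $y_*$.
\end{proof}

\section{Decomposition and rigidity theorems}\label{sec-rig}

In this section, $(M,F)$ is closed and has nonpositive flag curvature, so (H) holds. We denote the universal cover by $\widetilde M$.

\begin{theorem}\label{decomp}
Suppose that $\rank(M,F)\ge2$. Then $F$ is invariant under the parallel transport of a nonpositively curved Riemannian metric $h$ of the same rank. In the de Rham decomposition
\[(\widetilde M,h)=\R^l\times M_1\times\cdots\times M_q,\]
each $M_i$ either is a symmetric space of noncompact type and rank $\ge2$, or has rank one. In the latter case $F^2$ restricts to a constant multiple of $h$ on $M_i$. In particular, if $(\widetilde M,h)$ is irreducible, then it is symmetric.
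\end{theorem}
\begin{proof}
By Theorem \ref{main} and Szab\'o's theorem \cite{Sz}, the connection of $F$ is the Levi--Civita connection of a metric $h$, and its parallel transport preserves $F$. The Jacobi operators of $F$ and $h$ coincide as endomorphisms. Thus $h$ is nonpositively curved and has the same rank, and Theorem \ref{Riem} applies.

By the Berger--Simons theorem \cite{Si}, the holonomy group of an irreducible factor which is not symmetric of rank $\ge2$ is transitive on the unit sphere. On such a factor $F^2/h$ is constant.
\end{proof}

\begin{remark}
Conversely, let $h$ be nonpositively curved. Every holonomy invariant Minkowski norm extends by parallel transport to a Berwald metric of nonpositive flag curvature and the same rank. Thus Theorem \ref{decomp} describes all metrics of higher rank.
\end{remark}

\begin{theorem}\label{group}
Suppose that $\pi_1(M)$ is quasi-isometric to the fundamental group of a closed nonpositively curved Riemannian manifold $M_0$ of rank $\ge2$. Then $\rank(M,F)\ge2$, and $F$ is Berwald.
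\end{theorem}
\begin{proof}
Suppose that the rank is one. The vectors of rank one form an open set, so there is a recurrent unit vector $y$ of rank one. Lift it to a point $o\in\widetilde M$, and let $S_o$ be the indicatrix at $o$. By the Cartan--Hadamard theorem \cite{BCS}, $\exp_o$ gives global polar coordinates. All the metrics $g_v$ are uniformly equivalent. In this proof $\Lambda_T$ acts on $v^\perp=T_vS_o$.

\textbf{Step 1.} By Theorem \ref{Riem}, $\widetilde M_0$ is a product or a symmetric space of higher rank. Its Tits boundary has diameter $\pi$, so any two points of a sphere of radius $r$ are joined on that sphere by a path of length at most $\pi r$ \cite{BGS}. Combining such paths with radial segments and transferring them by the quasi-isometry, we obtain $c\ge1$ with the following property. For large $r$, any two points of $\widetilde M$ at distance $r$ from $o$ are joined by a path of length at most $cr$ which stays at distance at least $r/c$ from $o$.

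For a curve $\sigma$ in $S_o$, put
\[L_T(\sigma):=\frac1T\int|\Lambda_T\sigma'|\,ds.\]
This is a Riemannian length on $S_o$, and it is nondecreasing in $T$. Fix $y'\ne y$ in $S_o$, and project radially the paths joining $\exp_o(ry)$ to $\exp_o(ry')$. By the Gauss lemma, we obtain curves $\sigma_r$ from $y$ to $y'$ with $L_{r/c}(\sigma_r)$ bounded.

By the Arzel\`a--Ascoli theorem and the lower semicontinuity of length, there is a unit speed Lipschitz curve $\sigma$ from $y$ to $y'$ with $\sup_TL_T(\sigma)<\infty$. Put $J_s(t):=\Lambda_t\sigma'(s)$. By monotone convergence,
\[\omega(s):=\lim_{T\to\infty}|J_s(T)|/T\]
is an integrable function of $s$.

\textbf{Step 2.} There are $\tau\ge1$ and a ball $\mathcal O\subset SM$ of some radius $2\varepsilon$ about $y$, in an auxiliary Riemannian metric, such that
\[|J(\tau)|+|J(-\tau)|\ge3|J(0)|\]
for every normal Jacobi field along $\gamma_v$, $v\in\mathcal O$. Otherwise a limit would give a nonzero bounded normal Jacobi field along $\gamma_y$, which is parallel by convexity.

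Suppose that $t\ge\tau$ and $\varphi_t\sigma(s)$ projects into $\mathcal O$. Since $|J_s|$ is increasing, we get $|J_s(t+\tau)|\ge2|J_s(t)|$. By convexity, $\omega(s)\ge|J_s(t)|/\tau$.

\textbf{Step 3.} Let $t_j\to+\infty$ be return times of $y$, and fix $s_0>0$. Since $0\le U_{-t}\le U_{-1}$ for $t\ge1$, the speed of $s\mapsto\varphi_{t_j}\sigma(s)$ is comparable to $|J_s(t_j)|\ge t_j$, with uniform constants. For large $j$, this curve therefore has an initial arc of length $\varepsilon$ which projects into $\mathcal O$ and has parameters in $[0,s_0]$. By Step 2,
\[\int_0^{s_0}\omega\,ds\ge c'\varepsilon/\tau,\]
where $c'>0$ is independent of $s_0$. This contradicts the integrability of $\omega$. Thus the rank is at least two, and Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{cor}
\leavevmode
\begin{itemize}
\item[1)] If $F$ is reversible and $\dot R=0$, then $F$ is Berwald and its geodesic symmetries are local isometries.
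\item[2)] If $F$ is a strongly convex weakly K\"ahler--Finsler metric of rank $\ge2$, then $F$ is K\"ahler--Berwald.
\end{itemize}
\end{corollary}
\begin{proof}
1) The smooth function $f:=\det(R|_{y^\perp})$ on $SM$ is flow invariant, and $\{f\ne0\}$ is the set of unit vectors of rank one. By Lemma \ref{vanish}, $df=0$ on this set. If it is nonempty, then $f$ is a nonzero constant, so the flag curvature is negative and Foulon's theorem \cite{Fo} applies.

Otherwise Theorem \ref{decomp} applies. The Jacobi operators of $h$ are parallel along geodesics, so $h$ is locally symmetric. Each geodesic symmetry is affine, and its differential $-\mathrm{Id}$ at the center preserves $F$. Since $F$ is invariant under parallel transport, the symmetry preserves $F$.

2) The geodesic equation of a weakly K\"ahler--Finsler metric is $\ddot z^i+\mathbb G^i(z,\dot z)=0$, where $\mathbb G^i(z,\lambda v)=\lambda^2\mathbb G^i(z,v)$ for $\lambda\in\mathbb C^*$ \cite{AP}. By Theorem \ref{main}, $\mathbb G^i$ is a quadratic polynomial in $(v,\bar v)$, so it is holomorphic in $v$. By a criterion of H. Xia and C. Zhong, recalled in \cite[Section 3]{GZ}, a weakly K\"ahler--Finsler metric with $\partial\mathbb G^i/\partial\bar v^l=0$ is K\"ahler--Finsler. By the theorem of Ge and Zhou \cite{GZ}, it is K\"ahler--Berwald.
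\end{proof}

\end{document}
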